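# Boundary representations of discrete subgroups of $\mathrm{SL}_d(\mathbb R)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a Zariski dense discrete subgroup of $\mathrm{SL}_d(\mathbb R)$, $d\ge3$, and let $\mu$ be a finitely supported generating measure on $\Gamma$. We show that the quasi-regular representation on the Poisson boundary of $(\Gamma,\mu)$ is irreducible whenever the harmonic measure does not have full dimension. This proves the conjecture of Bader and Muchnik for all such random walks when $\Gamma$ has infinite covolume. For lattices, such as $\mathrm{SL}_d(\mathbb Z)$, it leaves only the case of a singular measure of full dimension. Under the same hypothesis, the representation determines the harmonic measure class up to time reversal.

**Contents.** 1. Introduction. 2. Quasi-regular unitary representations. 3. Entropy formula. 4. Shadow lemma. 5. Harish-Chandra estimates. 6. Irreducibility of the boundary representation.

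## 1. Introduction

Let $G=\mathrm{SL}_d(\mathbb R)$ with $d\ge3$, and let $X$ be the variety of complete flags in $\mathbb R^d$. Throughout, $\Gamma<G$ is a Zariski dense discrete subgroup, and $\mu$ is a probability measure whose support is finite and generates $\Gamma$ as a semigroup. We do not assume that $\mu$ is symmetric. There is a unique $\mu$-stationary probability measure $\nu$ on $X$, the *harmonic measure*, and $(X,\nu)$ is the Poisson boundary of $(\Gamma,\mu)$. The quasi-regular representation $\pi_\nu$ of $\Gamma$ on $L^2(X,\nu)$ is the *boundary representation*. When $\nu$ is singular, $G$ does not preserve its class, and the representation theory of $G$ is not available.

**Main results.** Our first result is the following.

**Theorem 1.1** (See Corollary 2.2). *The representation $\pi_\nu$ is irreducible in each of the following cases:*

1. *$\Gamma$ is not a lattice;*
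2. *$\Gamma$ is a lattice and $\dim\nu<\dim X$;*
3. *$\Gamma$ is a lattice and $\nu$ is not singular with respect to Lebesgue measure.*

Case 3 is due to Cowling and Steger [CS]. The one case not covered is that of a singular harmonic measure of full dimension on a lattice. We do not settle this case, and we do not know whether it occurs.

Let $h$ be the asymptotic entropy of $\mu$, let $\lambda_1>\dots>\lambda_d$ be its Lyapunov exponents, and put $\Lambda=\sum_{i<j}(\lambda_i-\lambda_j)$. Cases 1 and 2 both imply $h<\Lambda$. Write $\check\nu$ for the harmonic measure of $\check\mu(g)=\mu(g^{-1})$.

**Theorem 1.2** (See Theorem 2.1). *Assume $h<\Lambda$. Then $\pi_\nu$ is irreducible. If $\pi_\nu$ is contained in the quasi-regular representation of a $\Gamma$-quasi-invariant probability measure $m$ on $X$, then $\nu\ll m$ or $\check\nu\ll m$.*

In particular, two symmetric walks with $h<\Lambda$ have equivalent boundary representations if and only if their harmonic measures are equivalent.

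A key step is an exact formula for the entropy $q(H)$ retained when the open Schubert cell $U$ is projected to a quotient $U/H$. Below, $|U/H|$ is the sum of the exponents $\lambda_i-\lambda_j$ that occur in $U/H$.

**Theorem 1.3** (See Theorem 3.1). *For every subgroup $H<U$ generated by root groups, $q(H)=\min\{h,|U/H|\}$.*

**Historical remarks.** The problem comes from the following conjecture.

**Conjecture 1.4** (Bader–Muchnik [BM]). *The Poisson boundary of a spread-out random walk on a locally compact group has an irreducible quasi-regular representation.*

The conjecture fails for some solvable groups [BHO]. Irreducibility has been proved in several negatively curved settings: for Patterson–Sullivan measures of hyperbolic groups and of many CAT($-1$) actions [BM, Ga, Boy], and for finitely supported symmetric walks on hyperbolic groups (see [Bou]). Ma [Ma] treated mapping class groups with the Thurston measure, and that paper is our starting point. For lattices in higher rank, the earlier results known to us [CS, BLP] concern the Lebesgue class.

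The entropies $q(H)$ were introduced by Ledrappier and Lessa [LL], who proved the upper bound in Theorem 1.3. Lower bounds of this kind underlie the Lyapunov dimension formulas of Bárány–Hochman–Rapaport [BHR], Li–Pan–Xu [LPX] (for $d=3$) and Li–Pan–Zhang [LPZ]. We give a direct proof of the version we need.

**Strategy of the proof.** The arguments of [BM, BLP, Ma] average the representation against the Harish-Chandra function. We have no uniform control of that function here, so we study an arbitrary intertwiner along a typical trajectory. This is in the spirit of Bruhat's decomposition of intertwiners [Br] and of the comparison of boundary realizations by Kuhn and Steger [KS].

A typical trajectory follows a flat, and a matrix coefficient receives a contribution from each Weyl chamber of that flat. Two of these chambers contain the ends of the trajectory. The others have no analogue in rank one, and the main task is to control them.

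In Section 3 we prove Theorem 1.3. The argument compares two trajectories with the same projection, as in the exponential drift of Benoist and Quint [BQ1]. When $h<\Lambda$, the formula gives a strict entropy inequality for every intermediate chamber. We use this inequality twice. In Section 4 it shows that two typical trajectories cannot run parallel in a flat, which gives a shadow lemma. In Section 5 it shows that time spent near intermediate chambers has an exponential cost. It follows in Section 6 that a real intertwiner has constant sign off the diagonal, and a Perron–Frobenius argument finishes the proof.

## 2. Quasi-regular unitary representations

### 2.1. Quasi-regular representations of discrete groups

For a $\Gamma$-quasi-invariant probability measure $m$ on $X$, put
$$\pi_m(g)f(x)=f(g^{-1}x)\Big(\frac{d\,gm}{dm}(x)\Big)^{1/2},\qquad f\in L^2(m).$$
This unitary representation preserves non-negative functions. A bounded intertwiner is *real* if it preserves real functions. Every intertwiner has the form $T_1+iT_2$ with $T_1,T_2$ real intertwiners. We write $\operatorname{supp}f$ for the closed essential support of $f$.

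### 2.2. Boundary representations of subgroups of $\mathrm{SL}_d(\mathbb R)$

**Roots and standard subgroups.** Let $P$ be the upper triangular group, and let $N$ and $U$ be the upper and lower unipotent groups. The coordinate flags in $X=G/P$ are denoted by $x_\sigma$. Among them are the standard flag $x_+$ and the opposite flag $x_-$. Let $\mathfrak a$ be the space of traceless diagonal matrices, and let $\lambda=(\lambda_1,\dots,\lambda_d)\in\mathfrak a$.

A *root* is an interval $\alpha=[i,j]$ with integer ends $1\le i<j\le d$. It is *simple* if $j=i+1$. The sum of two adjacent roots is their union. We put $\alpha(s)=s_i-s_j$ for $s\in\mathfrak a$, and call $|\alpha|=\alpha(\lambda)$ the *length* of $\alpha$. Let $\Sigma$ be the set of roots. For $R\subset\Sigma$ put $|R|=\sum_{\alpha\in R}|\alpha|$, so that $|\Sigma|=\Lambda$.

Write $y_\alpha$ for the $(j,i)$ entry of a matrix $y$, and $e_\alpha$ for the corresponding matrix unit. For diagonal $a$ put $a^\alpha=a_i/a_j$, so that $(a^{-1}ya)_\alpha=a^\alpha y_\alpha$. Define
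$$B_t=\{y\in U:\ |y_\alpha|\le e^{-t|\alpha|}\text{ for all }\alpha\}.$$

If $R\subset \Sigma$ is closed under sums of adjacent roots, then $H=U_R=I+\operatorname{span}\{e_\alpha:\alpha\in R\}$ is a group. We call it a *standard subgroup* and put $|U/H|=|\Sigma\setminus R|$. It is normal in $U$ exactly when every root containing a root of $R$ lies in $R$.

Each coset $yH$ has a unique *reduced* representative $I+\sum_{\alpha\notin R}t_\alpha(y)e_\alpha$. The $t_\alpha$ are polynomials with linear part $y_\alpha$, and we use them as Euclidean coordinates on $U/H$. By equivariance under diagonal conjugation, each monomial of $t_\alpha$ is indexed by a subdivision of the interval $\alpha$.

**Random walks.** Let $\Omega$ be the space of sequences $\omega=(g_k)_{k\in\mathbb Z}$, with measure $\mathbb P=\mu^{\mathbb Z}$ and shift $\theta$. Put $w_0=e$, $w_k=w_{k-1}g_k$ and $\mathcal F_k=\sigma(g_j:j\le k)$. The following facts can be found in [BQ2].

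Almost surely $w_n\nu\to\delta_\xi$ and $w_{-n}\check\nu\to\delta_\eta$. The flags $\xi$ and $\eta$ are independent and transverse, with laws $\nu$ and $\check\nu$. Both measures are non-atomic, quasi-invariant and ergodic.

Choose an $\mathcal F_0$-measurable $\kappa\in\mathrm{SO}(d)$ with $\kappa x_-=\eta$. Define $u\in U$ by $\xi=\kappa ux_+$, and put $\Phi=\kappa u$. We write $\xi_k,\eta_k,\kappa_k,u_k,\Phi_k$ for the compositions with $\theta^k$. Then $\kappa^{-1}w_k\kappa_k=v_ka_k$ with $v_k\in U$ and $a_k$ diagonal. These are $\mathcal F_k$-measurable for $k\ge0$, and
$$u=v_ka_ku_ka_k^{-1},\qquad w_k\Phi_k=\Phi a_k .\tag{2.1}$$

- **(F1)** $\mathbb E\log\|u\|<\infty$, and $\frac1k\log|a_k|\to\lambda$ almost surely and in $L^1$ as $k\to\pm\infty$. In particular $\log\|u_k\|=o(|k|)$ and $u^{-1}v_k\in B_{k-o(k)}$.
- **(F2)** For polynomials $p\ne0$ on $U$ of bounded degree, $\mathbb P(|p(u)|\le\delta\|p\|\mid\mathcal F_0)\le C\delta^c$, with $C,c>0$ depending only on $\mu$ and the degree.
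- **(F3)** For distinct roots $\alpha,\beta$, we have $\big|\log|a_k^\alpha/a_k^\beta|\big|\to\infty$ in probability as $k\to\infty$.

Fact (F2) is Guivarc'h's regularity theorem [BQ2, Ch. 14]. Indeed, the polynomials in question are matrix coefficients of a highest weight vector in a single irreducible representation. Fact (F3) follows from the non-degenerate central limit theorem [GG].

We write $\mathbf H$ for Shannon entropy and $\mathbf I$ for mutual information. Since $(X,\nu)$ is the Poisson boundary [Le, Ka], we have $\mathbf I(g_1;\xi)=h>0$. Also, $-\frac1n\log\mu^{*n}(w_n)\to h$ almost surely. The reversed walk $(w_{-k})$ has step distribution $\check\mu$, and it has the same $h$ and $\Lambda$.

**Main theorem.** We can now state the result.

**Theorem 2.1.** *Assume $h<\Lambda$. Then $\pi_\nu$ is irreducible. If $m$ is quasi-invariant and there is a non-zero intertwiner from $\pi_\nu$ to $\pi_m$, then $\nu\ll m$ or $\check\nu\ll m$.*

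**Corollary 2.2.** *If $\pi_\nu$ is reducible, then $\Gamma$ is a lattice, $\nu$ is singular, and $\dim\nu=\dim X$.*

*Proof.* By [LL, Theorem 1.1], $h\le\Lambda$, and equality implies $\dim\nu=\dim X$. So Theorem 2.1 gives the last assertion.

Let $\psi_\Gamma$ be Quint's growth indicator. Most of the mass of $\mu^{*n}$ lies on elements with Cartan projection $n\lambda+o(n)$, so $h\le\psi_\Gamma(\lambda)$. If $\Gamma$ is not a lattice, then $\psi_\Gamma(\lambda)\le\Lambda-\Theta(\lambda)<\Lambda$, where $\Theta$ is half the sum of a maximal strongly orthogonal system of positive roots ([Q], [LO, Theorem 7.1]). Hence $\Gamma$ must be a lattice.

A lattice acts ergodically for Lebesgue measure. So if $\nu$ is not singular, it is equivalent to Lebesgue measure, and $\pi_\nu$ is irreducible by [CS] or [BLP]. ∎

**Notations.**

- $D(g,g')=\log\max\{\|g^{-1}g'\|,\|g'^{-1}g\|\}$ is a left-invariant pseudometric on $G$. By discreteness, a $D$-ball of radius $r$ contains at most $Ce^{Cr}$ points of $\Gamma$.
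- $B(x,r)$ is an open ball for a fixed Riemannian metric on $X$.
- $\operatorname{Gr}(g)=\sum_{n\ge0}\mu^{*n}(g)$ is the Green function.
- Times used as indices are rounded to integers.

## 3. Entropy formula

For a standard subgroup $H$, put $x_H=uH$ and $q(H)=\mathbf I(g_1;x_H\mid\mathcal F_0)$. Then $q$ decreases as $H$ increases, and $q(\{I\})=h$. Given $\mathcal F_k$, the cosets $uH$ and $u_kH$ determine each other. The chain rule therefore gives
$$\mathbf I(\mathcal F_t;x_H\mid\mathcal F_s)=(t-s)q(H),\qquad 0\le s\le t.\tag{3.1}$$

**Theorem 3.1.** *For every standard subgroup $H$, we have $q(H)=\min\{h,|U/H|\}$.*

The proof occupies this section. It does not use the hypothesis $h<\Lambda$. Throughout the section $n\to\infty$, and estimates on random quantities are meant to hold with probability tending to one.

### 3.1. Information and prediction

**Lemma 3.2.** *Let $\mathsf x$ be a measurable map from $\Omega$ to $E=U/H$ or $E=X$, and let $\epsilon>0$. There are $\delta>0$ and a function $\varphi(\omega,x,g)$ on $\Omega\times E\times\operatorname{supp}\mu$ with the following properties. It is $\mathcal F_0$-measurable in $\omega$, its logarithm is bounded, and $\sum_g\mu(g)\varphi(\omega,x,g)=1$. Moreover,*
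$$\psi(\omega)=\inf\{\log\varphi(\omega,x,g_1):\operatorname{dist}(x,\mathsf x(\omega))\le\delta\}$$
*satisfies $\mathbb E\psi\ge\mathbf I(g_1;\mathsf x\mid\mathcal F_0)-\epsilon$.*

*Proof.* The information is the mean of $\log\big(\mathbb P(g_1\mid\mathcal F_0,\mathsf x)/\mu(g_1)\big)$. Mix this conditional law with a small multiple of $\mu$, so that it is bounded below. Then approximate it in probability by a continuous function of the past and of $x$, with values in the same compact convex set. Finally let $\delta\to0$ and use dominated convergence. ∎

We call $\varphi$ a *test function*. Take $\mathsf x=x_H$. For $y\in U$ put
$$y^{(k)}=a_k^{-1}v_k^{-1}ya_k=u_k\cdot a_k^{-1}(u^{-1}y)a_k,\qquad M_t(y)=\prod_{0\le k<t}\varphi(\theta^k\omega,y^{(k)}H,g_{k+1}).\tag{3.2}$$
If $y$ is $\mathcal F_0$-measurable, then $\mathbb E[M_t(y)\mid\mathcal F_0]=1$.

Let $0\le s<t$ be fixed multiples of $n$, and let $\mathcal Y\supset\mathcal F_0$ be a $\sigma$-algebra on an extension of $\Omega$. We say that $\mathcal Y$ *predicts $H$ for $\omega$ on $[s,t]$* if there are $\mathcal Y\vee\mathcal F_k$-measurable points $y_k\in U$ such that
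$$\operatorname{dist}(y_k^{(k)}H,u_kH)\to0$$
in probability, with $k$ uniform in $[s,t]$. By (3.2), this holds if some $\mathcal Y$-measurable $y$ satisfies $u^{-1}y\in B_{t-o(n)}H$.

An *$H$-mate of $\omega$ at time $k$* is a sequence $\tilde\omega$ sampled from the conditional law of $\omega$ given $(\mathcal F_k,x_H)$, conditionally independently of all previous data. Objects attached to $\tilde\omega$ carry a tilde. The time is $0$ unless stated otherwise.

**Lemma 3.3.**

1. *We have $q(H)\le|U/H|$.*
2. *If $\mathcal Y$ predicts $H$ on $[s,t]$, then $\mathbf I(\mathcal F_t;\mathcal Y\mid\mathcal F_s)\ge(t-s)q(H)-o(n)$. We may also let $H=H(k)$ be an $\mathcal F_k$-measurable member of a fixed family of standard subgroups, provided that $\mathbb P(H(k)\ne H(k-L))\to0$ for each fixed $L$. The bound then holds with the minimum of $q$ over the family.*
3. *Let $\tilde\omega$ be an $H$-mate, let $\mathcal D$ be the $\sigma$-algebra of all previous data, and let $\mathcal F_0\subset\mathcal Y\subset\mathcal D$. Then*
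$$\mathbf I(\tilde{\mathcal F}_t;\mathcal D\mid\mathcal Y)=tq(H)-\mathbf I(\tilde{\mathcal F}_t;\mathcal Y\mid\mathcal F_0).$$

*Proof.* (1) Let $m$ be a probability measure on $U/H$ with a positive continuous density. By (F1) and the ergodic theorem, $M_n\ge e^{(q(H)-2\epsilon)n}$ on $uB_{(1+\epsilon)n}H$. This set has $m$-measure at least $e^{-(1+\epsilon)n|U/H|-o(n)}$. Since $\mathbb E\int M_n\,dm=1$, the claim follows.

(2) By Gibbs' inequality,
$$\mathbf I(g_{k+1};\mathcal Y\mid\mathcal F_k)\ge\mathbb E\log\varphi(\theta^k\omega,y_k^{(k)}H,g_{k+1}).$$
On average over $k$, the right side is at least $\mathbb E[\psi_{H}\circ\theta^k]-o(1)$. Now sum over $k$. For variable $H$, replace $H(k)$ by $H(k-L)$, and use that $\mathbb E[\psi\mid\mathcal F_{-L}]\to\mathbb E\psi$ as $L\to\infty$.

(3) Conditional independence and (3.1) give $\mathbf I(\tilde{\mathcal F}_t;\mathcal D\mid\mathcal F_0)=tq(H)$. Apply the chain rule. ∎

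### 3.2. Reduction to full subgroups

Let $\nu_H^\omega$ be the conditional law of $u$ given $(\mathcal F_0,x_H)$. It is carried by the affine space $uH$. We call $H$ *full* if $\nu_H^\omega$ almost surely gives no mass to proper affine subspaces of $uH$.

**Lemma 3.4.** *Each standard subgroup $H$ contains a full standard subgroup $H^\flat$ with $q(H^\flat)=q(H)$. If $H$ is full, then $H^\flat=H$. If $H\subset K$, then $H^\flat\subset K^\flat$.*

*Proof.* A probability measure on an affine space is uniquely a countable sum of measures $m_L$, where $m_L$ is carried by the affine subspace $L$ and gives no mass to its proper affine subspaces. The $m_L$ are mutually singular, so almost every point is assigned to one $L$. This assignment is unchanged on passing to an absolutely continuous measure.

Let $L(\omega)=u(I+\mathcal A(\omega))$ be the subspace assigned to $u$ by $\nu_H^\omega$. Conditioning further on $g_1$ gives an absolutely continuous measure. So (2.1) yields $\mathcal A(\theta^k\omega)=a_k^{-1}\mathcal A(\omega)a_k$. By (F3), the right side approaches the finite set of coordinate subspaces in probability. By stationarity and ergodicity, $\mathcal A$ is a constant coordinate subspace.

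For $m_L$-typical points $u,u'$, the element $u^{-1}u'$ preserves $I+\mathcal A$ under left multiplication. Such elements span $I+\mathcal A$ affinely. Hence $H^\flat=I+\mathcal A$ is a standard subgroup, and it is full by construction.

Put $p(\omega)=\nu_H^\omega(uH^\flat)>0$. Then
$$q(H^\flat)-q(H)=\mathbf I(g_1;x_{H^\flat}\mid\mathcal F_0,x_H)=\mathbb E[\log p\circ\theta-\log p]=0,$$
because an integrable coboundary has mean zero.

Finally, let $H\subset K$. The measure $\nu^\omega_K$ is carried by countably many cosets of $K^\flat$, and hence so is $\nu_H^\omega$. This forces $H^\flat\subset K^\flat$. ∎

**Proposition 3.5.** *If $H\ne\{I\}$ is full, then $q(H)=|U/H|$.*

This implies Theorem 3.1. Indeed, if $q(H)<h$, then $H^\flat\neq\{I\}$, so $q(H)=|U/H^\flat|\ge|U/H|$.

We prove the proposition by descending induction on $\dim H$. The case $H=U$ is trivial. Fix a full subgroup $H=U_R$ different from $\{I\}$ and $U$. The induction hypothesis, applied to $K^\flat$, gives
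$$K\supset H\ \text{ and }\ q(K)<q(H)\quad\Longrightarrow\quad q(K)=|U/K|.\tag{3.3}$$
It therefore suffices to find a standard subgroup $H'\supsetneq H$ with
$$q(H)-q(H')\ge|U/H|-|U/H'|.\tag{3.4}$$

### 3.3. The non-normal case

Assume that $H$ is not normal in $U$, and let $K_0$ be its normal closure. The roots of $K_0$ are those containing a root of $R$. Let $\tilde\omega$ be an $H$-mate, and put $\zeta=u^{-1}\tilde u\in H$.

For a simple root $\beta=[p,p+1]\notin R$, let $\mathcal O(\beta)$ be the set of roots $z=[i,j]\supset\beta$ outside $R$ such that each of $[i,p]$ and $[p+1,j]$ is a point or lies in $R$. For such $z$ put
$$c_z=(\zeta^{-1}e_\beta\zeta)_z=(\zeta^{-1})_{j,p+1}\,\zeta_{p,i}.$$
By fullness and the symmetry between $\omega$ and $\tilde\omega$, almost surely $c_z\ne0$.

Let $r$ be the maximum of $|z|/|\beta|$ over all these pairs. Since $H$ is not normal, $r>1$. Fix $\beta$ attaining the maximum, and put $Z=\{z\in\mathcal O(\beta):|z|=r|\beta|\}$. By maximality, $H_z=U_{R\cup\{z\}}$ is a standard subgroup for each $z\in Z$.

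**Step 1: $q(K_0)=|U/K_0|$.** Since $K_0$ is normal and contains $\zeta$, the point $v_n$ shows that $\mathcal F_n$ predicts $K_0$ for $\tilde\omega$ on $[0,n]$. By Lemma 3.3,
$$\mathbf I(\tilde{\mathcal F}_n;\omega\mid\mathcal F_n)\le n\big(q(H)-q(K_0)\big)+o(n).\tag{3.5}$$
Fix $z\in Z$ and consider the $\mathcal F_n\vee\tilde{\mathcal F}_n$-measurable polynomial $p(y)=t_z(\tilde v_n^{-1}v_na_nya_n^{-1})$. Since $uH=\tilde uH$,
$$|p(u_n)|=|t_z(\tilde v_n^{-1}\tilde u)|\le e^{-n|z|+o(n)}.$$
Since $\tilde v_n^{-1}v_n\to\zeta^{-1}$, the coefficient of $y_\beta$ in $p$ is $(c_z+o(1))/a_n^\beta$. Thus $\|p\|\ge e^{-n|\beta|-o(n)}$.

So, for some $c>0$, the event $|p(u_n)|<e^{-cn}\|p\|$ has probability tending to one. By (F2), it would have exponentially small probability if $\tilde{\mathcal F}_n$ and $\omega$ were conditionally independent given $\mathcal F_n$. By data processing, the left side of (3.5) grows linearly. Hence $q(K_0)<q(H)$, and (3.3) applies.

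Put $K=K_0U_{\{\beta\}}$. By Step 1 and Lemma 3.3(1),
$$q(K_0)-q(K)\ge|\beta|.\tag{3.6}$$

**Step 2: comparison of the two frames.** We claim that, for $c>0$ small, all $y\in K\cap B_{(1-c)rn}$ and all $\gamma\notin R$ satisfy
$$t_\gamma(\zeta^{-1}y)=\mathbf 1_Z(\gamma)\,c_\gamma y_\beta+O\big(e^{-(1+2c)n|\gamma|}\big).\tag{3.7}$$
The implied constant depends on $\zeta$.

A monomial of $t_\gamma(\zeta^{-1}y)=t_\gamma(\zeta^{-1}y\zeta)$ corresponds to a subdivision of $\gamma$ into $y$-intervals and $\zeta$-intervals, the latter lying in $R$. Let $l$ be the total length of the $y$-intervals. Split them into simple roots. Then merge consecutive pieces whose union lies in $R$, for as long as this is possible.

Now attach each remaining piece in $R$ to an adjacent simple piece outside $R$. Each resulting group belongs to some $\mathcal O(\beta')$, so $|\gamma|\le rl$. If a $y$-interval contains a root of $R$, we can merge that root first, and the inequality is strict. Otherwise, since $y\in K$, the only $y$-interval is $\beta$. Then equality holds exactly when $\gamma\in Z$. This proves (3.7).

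**Step 3: counting information.** Put $b=(1+c)n$ and $\mathcal Y=\mathcal F_{rn}\vee\sigma(x_K)$. Let $\bar u$ be the reduced representative of $u_{rn}K$. Consider the $\mathcal Y$-measurable curve
$$y^s=v_{rn}a_{rn}\bar u\,a_{rn}^{-1}(I+se_\beta),\qquad |s|\le e^{-(1-c/2)rn|\beta|}.$$
We have $u^{-1}y^s\in K\cap B_{(1-c)rn}$. Its $\beta$-entry is $s-s_*$, where $|s_*|\le e^{-rn|\beta|+o(n)}$. By (3.7), the point $y^0$ predicts $H$ for $\tilde\omega$ on $[0,n]$.

For $n\le k\le b$, (3.7) shows that the coordinates of $\tilde a_k^{-1}\tilde u^{-1}y^s\tilde a_kH$ are
$$c_z(s-s_*)\tilde a_k^z+o(1)\quad(z\in Z),\qquad o(1)\quad\text{at all other roots}.\tag{3.8}$$
Choose $s_k$ minimizing the norm of $\tilde a_k^{-1}\tilde v_k^{-1}y^s\tilde a_kH$. This choice is $\mathcal Y\vee\tilde{\mathcal F}_k$-measurable. Comparison with $s=s_*$ shows that the minimum is bounded in probability. Hence so is (3.8) at $s=s_k$.

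Let $z(k)\in Z$ maximize $|\tilde a_k^z|$. By (F3), all coordinates in (3.8) other than $z(k)$ tend to zero at $s=s_k$. Also, $z(k)=z(k-L)$ with probability tending to one. So $\mathcal Y$ predicts $H_{z(k)}$ for $\tilde\omega$ on $[n,b]$, and Lemma 3.3 gives
$$\mathbf I(\tilde{\mathcal F}_b;\omega\mid\mathcal Y)\le cn\max_{z\in Z}\big(q(H)-q(H_z)\big)+o(n).$$

On the other hand, $u^{-1}y^{s_b}\in(I+(s_b-s_*)e_\beta)K_0$, and $|s_b-s_*|\le e^{-rb|\beta|+o(n)}$ by (3.8). So $\mathcal Y\vee\tilde{\mathcal F}_b$ predicts $K_0$ for $\omega$ on $[rn,rb]$. By Lemma 3.3(2), (3.1) and (3.6),
$$\mathbf I(\tilde{\mathcal F}_b;\omega\mid\mathcal Y)\ge crn\big(q(K_0)-q(K)\big)-o(n)\ge crn|\beta|-o(n).$$
Thus $q(H)-q(H_z)\ge r|\beta|=|z|$ for some $z\in Z$. This is (3.4).

### 3.4. The normal case

Assume now that $H$ is normal in $U$. Put
$$r=\min\{|\gamma|/|z|:\ z\notin R,\ \gamma\in R,\ z\subset\gamma\}>1.$$
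If a pair $(z,\gamma)$ attains the minimum, we call $\gamma$ a *source* of $z$. Let $Z$ be the set of roots that have a source.

Each $z\in Z$ is maximal in $\Sigma\setminus R$. Indeed, if $z\subsetneq z'\notin R$, then $(z',z'\cup\gamma)$ has a smaller ratio. Consequently, for $\alpha\in R$ and $z\notin R$,
$$|\alpha|\ge r|\alpha\cap z|,\quad\text{with equality only if $\alpha$ is a source of $z$.}\tag{3.9}$$
In particular, a source is never a sum of two roots of $R$.

The group $H'=U_{R\cup Z}$ is normal, and $H'/H\cong\mathbb R^Z$ is central in $U/H$. Put $\Delta=q(H)-q(H')$. We prove that $\Delta\ge|Z|$, which is (3.4).

**Step 1: changing the past.** Take the reduced representative of $u_nH$, and round each $z$-entry, $z\in Z$, down to a multiple of $e^{-(r-1)n|z|}$. Call the result $\bar u$, and put
$$y^0=v_na_n\bar ua_n^{-1},\qquad y=(y^0)^{-1}u\in H',\qquad V=(y_z)_{z\in Z}.$$
Both $y^0$ and $V$ are functions of $(\mathcal F_n,x_H)$. We always have $|V|\le e^{Cn}$. Moreover,
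$$|y_z|\le e^{-rn|z|+o(n)}\quad(z\in Z),\qquad|y_\alpha|\le e^{-n|\alpha|+o(n)}\quad(\alpha\in R).\tag{3.10}$$

Let $\omega'$ have the same increments as $\omega$ at positive times and an independent past. Let $\mathcal G$ be generated by $\mathcal F_n$, by $y^0$ and by this second past. Put $\mathcal G_1=\mathcal G\vee\mathcal F_{rn}$.

Write $\kappa y^0=\kappa'y'^0\mathsf d\,\mathsf n$, with $y'^0\in U$, $\mathsf d$ diagonal and $\mathsf n\in N$. These factors are $\mathcal G$-measurable. They converge in probability, since $y^0\to u$. The limit $\mathsf n_\infty$ satisfies $\mathsf n_\infty^{-1}x_-=\Phi^{-1}\eta'$. By (F2) for $\check\mu$, its law given $\omega$ gives no mass to algebraic hypersurfaces.

Define $F\in U$ by $\mathsf nyx_+=Fx_+$, so that $u'=y'^0\mathsf dF\mathsf d^{-1}$. The entry $F_\gamma$ is a convergent power series in the entries of $y$, uniformly for $\mathsf n$ in a compact set. By equivariance under diagonal conjugation, the intervals in each of its monomials cover $\gamma$. Its linear part is
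$$y_\gamma+\sum_{\alpha\supsetneq\gamma}c_{\gamma\alpha}(\mathsf n)y_\alpha,\qquad c_{\gamma\alpha}(\mathsf n)=(\mathsf ne_\alpha\mathsf n^{-1})_\gamma.$$
For fixed $\alpha$, the polynomials $c_{\gamma\alpha}$ with $\gamma\subset\alpha$ are non-zero and have distinct weights. They are therefore linearly independent.

Define a $\mathcal G_1$-measurable vector $Y$ by
$$Y_z=\sum_{\gamma\text{ source of }z}c_{z\gamma}(\mathsf n)\big((y^0)^{-1}v_{rn}\big)_\gamma,$$
and replace it by $0$ if its norm exceeds $1$. The entry $((y^0)^{-1}v_{rn})_\gamma$ differs from $y_\gamma$ by an amount exponentially smaller than $e^{-n|\gamma|}$. Applying (3.9) and (3.10) to each monomial, we find $c\in(0,r-1)$ such that
$$F_\gamma=\mathbf 1_Z(\gamma)(V_\gamma+Y_\gamma)+O\big(e^{-(1+2c)rn|\gamma|}\big),\qquad\gamma\notin R.\tag{3.11}$$
We take $c$ so small that replacing $(y^0)^{-1}v_{rn}$ by $y$ changes $Y$ only within this error.

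**Step 2: entropy estimates.** Put $b=(1+c)rn$ and $\rho^*_z=e^{-b|z|}$. Let $[\,\cdot\,]$ denote discretization of $\mathbb R^Z$ with mesh $\rho^*$. We claim that
$$\mathbf H([V]\mid\mathcal G),\ \ \mathbf H([V+Y]\mid\mathcal G)\le crn\Delta+o(n),\qquad\mathbf H([V]\mid\mathcal G_1)\ge crn\Delta-o(n).\tag{3.12}$$

Let $\hat\omega$ be an $H$-mate of $\omega'$. By (3.11), we have $F\in B_{rn-o(n)}H$ and $F\in B_bH'$. As both subgroups are normal, the point $y'^0$ shows that $\mathcal G$ predicts $H$ for $\hat\omega$ on $[0,rn]$, and predicts $H'$ on $[rn,b]$. Lemma 3.3 gives
$$\mathbf I(\hat{\mathcal F}_b;\omega,\omega'\mid\mathcal G)\le crn\Delta+o(n).$$
The $Z$-entries of $\mathsf d^{-1}(y'^0)^{-1}\hat v_b\mathsf d$ determine $[V+Y]$ up to $e^{o(n)}$ possibilities. This variable takes at most $e^{Cn}$ values, so Fano's inequality gives $\mathbf H([V+Y]\mid\mathcal G\vee\hat{\mathcal F}_b)=o(n)$. This proves the bound for $[V+Y]$. The same argument with $\omega$ in place of $\omega'$ proves the upper bound for $[V]$.

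For the lower bound, note that $y^0$ and $[V]$ together predict $H$ for $\omega$ on $[rn,b]$. By Lemma 3.3(2) and (3.1),
$$\mathbf H(y^0,[V]\mid\mathcal F_{rn},x_{H'})\ge crn\Delta-o(n).$$
Given $(\mathcal F_{rn},x_{H'})$, the entry $(u_n)_z$ is a known number plus $(a_n^z/a_{rn}^z)(u_{rn})_z$. An integer variable $j$ has entropy at most $2\mathbb E\log(1+|j|)+C$. So (F1) gives $\mathbf H(y^0\mid\mathcal F_{rn},x_{H'})=o(n)$. The second past is independent of $\omega$, and (3.12) follows.

**Step 3: Gaussian smoothing.** Let $W$ be an independent standard Gaussian vector in $\mathbb R^Z$. Products of vectors are taken coordinatewise. For a compactly supported law $m$ and a positive vector $\rho$, let $m_\rho$ be the density of $J+\rho W$, where $J$ has law $m$. Its *score* is
$$S_{m,\rho}(x)=\rho\,\nabla\log m_\rho(x)=-\mathbb E[W\mid J+\rho W=x].$$
The heat equation gives de Bruijn's identities
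$$-\rho_z\partial_{\rho_z}\mathrm{KL}(m_\rho\|m'_\rho)=\int(S_{m,\rho}-S_{m',\rho})_z^2\,m_\rho,\qquad-\rho_z\partial_{\rho_z}\mathbf I(J;J+\rho W)=1-\int(S_{m,\rho})_z^2\,m_\rho,\tag{3.13}$$
where $\mathrm{KL}$ is relative entropy.

Let $m$ and $m'$ be the laws of $V$ and $V+Y$ given $\mathcal G$. Let $m^1$ be the law of $V$ given $\mathcal G_1$. After normalization, smoothing and discretizing at scale $\rho^*$ give the same entropy up to $O(1)$. Since $Y$ is $\mathcal G_1$-measurable, (3.12) implies
$$\mathbf I(V+\rho^*W;\mathcal G_1\mid\mathcal G)=o(n),\qquad\mathbf I(V+Y+\rho^*W;\mathcal G_1\mid\mathcal G)=o(n).\tag{3.14}$$

We integrate (3.13) along a path of scales adapted to the sources. Fix $0<c_0<\min_\alpha|\alpha|$, and put
$$l_z(k)=\min_{\gamma\text{ source of }z}\log|a_k^\gamma|,\qquad\ell_z(k)=\max_{0\le j\le k}\big(l_z(j)+c_0(k-j)\big).$$
The increments of $\ell_z$ lie in $[c_0,C]$. The difference $\ell_z(k)-l_z(k)$ is non-negative and bounded in probability. In particular, $\ell_z(k)=kr|z|+o(k)$.

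Extend $\ell_z$ by linear interpolation. Fix $\delta>0$ and $0<c'<c$, and put $\rho_z(t)=\delta^{-1}e^{-\ell_z(t)}$ for $n\le t\le(1+c')n$. This path is $\mathcal G_1$-measurable, and it stays above $\rho^*$ with probability tending to one.

Let $t$ be uniform in this interval and independent of everything else. Write $\rho=\rho(t)$ and $f(w)=S_{m^1,\rho}(V+\rho w)$. The first identity in (3.13), together with (3.14), gives
$$f(W)\approx S_{m,\rho}(V+\rho W),\qquad f(W)\approx S_{m',\rho}(V+Y+\rho W).\tag{3.15}$$
Here $\approx$ means that the difference tends to zero in probability. The second identity, together with (3.12), gives
$$cr\Delta\ge c'r|Z|-C\,\mathbb E|f(W)|^2-o(1).\tag{3.16}$$

Let $A=\mathbb E_W[f(W)W^{\mathsf T}]$, where only $W$ is integrated. This matrix depends on $(\omega,t)$ and not on the second past. Since a score is a conditional expectation of $-W$,
$$\mathbb E|f(W)|^4\le C,\qquad\mathbb E|f(W)|^2=-\mathbb E\operatorname{tr}A.$$
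So it remains to show that $A\to0$ in probability, as $n\to\infty$ and then $\delta\to0$. Indeed, (3.16) with $c'\to c$ then gives $\Delta\ge|Z|$.

**Step 4: invariance of the score.** Let $k=\lceil t\rceil$, and let $\tilde\omega$ be an $H$-mate of $\omega$ at time $k$. We keep the same second past. Then $y^0,\mathsf n,V,\rho,m,m'$ are the same for $\omega$ and $\tilde\omega$.

Put $\zeta=u_k^{-1}\tilde u_k\in H$, so that $\tilde y=y\,a_k\zeta a_k^{-1}$. Write $\tau=\rho^{-1}(\tilde Y-Y)=\delta\tau^0$. Then
$$\tau^0_z\approx\sum_{\gamma\text{ source of }z}c_{z\gamma}(\mathsf n_\infty)\,s_{z\gamma}\,\zeta_\gamma,\qquad s_{z\gamma}=e^{\ell_z(t)}/a_k^\gamma.\tag{3.17}$$
To see this, expand $\tilde y_\gamma-y_\gamma$. There are no cross terms with both roots in $R$, because $\gamma$ is a source. Cross terms with a root in $Z$ are negligible by (3.10), because $1+c<r$.

The numbers $s_{z\gamma}$ are bounded in probability, and $\max_\gamma|s_{z\gamma}|\ge1/C$ for each $z$. In particular, $\tau$ is bounded in probability. It is also independent of $W$. So statements that hold with probability tending to one remain true when $W$ is replaced by $W+\tau$. Applying (3.15) to both $\omega$ and $\tilde\omega$, we obtain
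$$f(W+\tau)\approx S_{m',\rho}(V+\tilde Y+\rho W)\approx\tilde f(W)\approx S_{m,\rho}(V+\rho W)\approx f(W).$$

On the event $|\tau|\le1$,
$$\mathbb E_W[f(W+\tau)-f(W)]=\mathbb E_W\big[f(W)(e^{\tau\cdot W-|\tau|^2/2}-1)\big]=A\tau+O\big(|\tau|^2(\mathbb E_W|f(W)|^2)^{1/2}\big).$$
The left side tends to zero in probability, since the fourth moment bound gives uniform integrability. Dividing by $\delta$, we see that $A\tau^0\to0$ in probability, as $n\to\infty$ and then $\delta\to0$.

Finally, let $\mathbf e$ be any unit vector depending only on $(\omega,t)$. By (3.17),
$$\mathbf e\cdot\tau^0\approx\sum_\gamma p_\gamma(\mathsf n_\infty)\zeta_\gamma,\qquad p_\gamma=\sum_z\mathbf e_zs_{z\gamma}c_{z\gamma}.$$
By linear independence, some $p_\gamma$ has norm at least $1/C$. Given $(\omega,t)$, the variables $\mathsf n_\infty$ and $\zeta$ are independent, and their laws are fixed functions of $\omega$ and $\theta^k\omega$ respectively. The first law gives no mass to hypersurfaces. The second gives no mass to affine hyperplanes of $H$, because $H$ is full. Compactness of unit spheres now gives
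$$\lim_{\epsilon\to0}\limsup_{n\to\infty}\sup_{\mathbf e}\mathbb P(|\mathbf e\cdot\tau^0|<\epsilon)=0.$$
Taking for $\mathbf e$ the direction of the longest row of $A$ shows that $A\to0$. This completes the proofs of Proposition 3.5 and Theorem 3.1. ∎

From now on we assume $h<\Lambda$. Since $h>0$, there is $\epsilon_*>0$ such that
$$\min\{h,|R|\}+\min\{h,|\Sigma\setminus R|\}\ge h+\epsilon_*\qquad(\emptyset\ne R\ne\Sigma).\tag{3.18}$$
This is the only way in which the assumption is used.

## 4. Shadow lemma

A Weyl chamber has dimension $d-1$. The next lemma shows that the typical group elements near a given chamber nevertheless have only linear growth.

**Lemma 4.1.** *There are a set $E\subset\Omega$ of positive measure and constants $r_0,C>0$ with the following property. Put $O(e)=X$, and for $g\in\Gamma\setminus\{e\}$ put*
$$O(g)=\bigcup\{gB(\xi(\omega),r_0):\ \omega\in E,\ m\ge1,\ w_{-m}(\omega)=g^{-1}\}.$$
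*Then for every $x\in X$ and $T\ge1$, at most $CT$ elements $g$ with $D(e,g)\le T$ satisfy $x\in O(g)$.*

### 4.1. Parallel trajectories

Fix test functions for all standard subgroups, with error $\epsilon_0=\epsilon_*/10$. Let $\epsilon>0$ be much smaller than $\epsilon_0$. The constants $C$ in this subsection depend only on $\mu$.

Let $\mathcal E_\ell$ be the event that $\mu^{*\ell}(w_\ell)\ge e^{-(h+\epsilon)\ell}$ and that, for all $0\le k\le\ell$ and all $H$,
$$\big\|\log|a_k|-k\lambda\big\|\le\epsilon\ell,\qquad\log\|u_k\|\le\epsilon\ell,\qquad\sum_{0\le j<k}\psi_H\circ\theta^j\ge k\,\mathbb E\psi_H-\epsilon\ell.$$
Put
$$\mathcal T_\ell=\{b\in\Gamma:\ \mathbb P(\mathcal E_\ell,\,w_\ell=b)\ge e^{-(h+2\epsilon)\ell}\}.$$
For every $K$, almost surely for all large $\ell$,
$$\theta^j\omega\in\mathcal E_\ell\quad\text{and}\quad w_\ell(\theta^j\omega)\in\mathcal T_\ell\qquad\text{for all }|j|\le K\ell.\tag{4.1}$$
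The first assertion follows from the ergodic theorem, after bounding $-\log\mu^{*\ell}(w_\ell)$ by a sum over long blocks of fixed length. The second follows from Borel–Cantelli, since $\mathbb P(\mathcal E_\ell,\,w_\ell\notin\mathcal T_\ell)\le e^{-\epsilon\ell}$.

Call $s\in\mathfrak a$ *$\ell$-split* if each simple root satisfies either $|\alpha(s)|\le\epsilon\ell$ or $\alpha(s)\ge2\Lambda\ell$, and both alternatives occur. A *$(K,\ell)$-companion* of $\omega$ is a triple $(s,p,b)$ such that $s$ is $\ell$-split, $\|s\|\le K\ell$, $p\in\Gamma$, $b\in\mathcal T_\ell$, and
$$D(p,\Phi e^{-s})\le\epsilon\ell,\qquad D(pb,\Phi e^{\ell\lambda-s})\le\epsilon\ell.$$

**Lemma 4.2.** *If $\epsilon$ is small enough, then for every $K$, almost surely for all large $\ell$, no $\theta^j\omega$ with $|j|\le K\ell$ has a $(K,\ell)$-companion.*

*Proof.* By (4.1) and Borel–Cantelli, it suffices to show that the probability that $\omega\in\mathcal E_\ell$ has a companion is exponentially small in $\ell$.

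Say that $g\in G$ is *$U_R$-aligned* with $\omega$ if
$$D(g,\Phi u'e^{s'})\le C\epsilon\ell$$
for some $u'\in B_{(1-C\epsilon)\ell}$ and some $s'\in\mathfrak a$ with $\alpha(s')\ge(1-C\epsilon)\ell|\alpha|$ for all $\alpha\notin R$. In that case, let $y$ be the $U$-component of $\kappa^{-1}g$ in the decomposition $G=Ue^{\mathfrak a}\mathrm{SO}(d)$. Then $u^{-1}y=u'e^{s'}y_0e^{-s'}$ with $y_0\in U$ and $\|y_0\|\le e^{C'\epsilon\ell}$. Reduced coordinates show that $u^{-1}y\in B_{(1-C''\epsilon)\ell}U_R$.

On $\mathcal E_\ell$, this implies $M_t(y)\ge e^{(q(U_R)-2\epsilon_0)\ell}$ for $t=(1-C'''\epsilon)\ell$ and large $\ell$. So, for $\mathcal F_0$-measurable $g$, Markov's inequality gives
$$\mathbb P(\mathcal E_\ell,\ g\text{ is $U_R$-aligned with }\omega\mid\mathcal F_0)\le e^{-(q(U_R)-2\epsilon_0)\ell}.\tag{4.2}$$

Using a $1$-net, we may fix $s$ at the cost of a factor polynomial in $K\ell$. Let $R_1$ consist of the roots all of whose simple parts satisfy $|\alpha(s)|\le\epsilon\ell$, and let $R_2=\Sigma\setminus R_1$. Both sets are non-empty and define standard subgroups $H_1,H_2$. We count the choices of $p$ and $b$.

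*Choices of $p$.* On $\mathcal E_\ell$ we have $\|e^sue^{-s}\|\le e^{C\epsilon\ell}$, so $D(p,\kappa e^{-s})\le C\epsilon\ell$. Thus $p$ belongs to an $\mathcal F_0$-measurable list of size at most $e^{C\epsilon\ell}$.

*Choices of $b$.* Let $\hat\omega\in\mathcal E_\ell$ be any sequence with $w_\ell(\hat\omega)=b$, and put $g_0=\hat\Phi^{-1}p^{-1}\Phi e^{-s}$. Both $g_0$ and $e^{-\ell\lambda}g_0e^{\ell\lambda}$ have norm at most $e^{C\epsilon\ell}$. So the entries of $g_0$ below the diagonal are exponentially small. As $\det g_0=1$, its leading principal minors have absolute value at least $e^{-C\epsilon\ell}$.

Gaussian elimination, applied to both matrices, gives $g_0=u'p'$ with $u'\in B_{(1-C\epsilon)\ell}$, $p'\in P$ and $\|p'\|\le e^{C\epsilon\ell}$. Now
$$p^{-1}=\hat\Phi u'e^s\,(e^{-s}p'e^s)\,\Phi^{-1},$$
and the last two factors have norm at most $e^{C\epsilon\ell}$. Hence $p^{-1}$ is $H_1$-aligned with every such $\hat\omega$. By (4.2) and the definition of $\mathcal T_\ell$, the element $b$ belongs to a list that depends only on $p$ and $s$ and has size at most $e^{(h+2\epsilon-q(H_1)+2\epsilon_0)\ell}$.

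Finally, $pb$ is $H_2$-aligned with $\omega$. Apply (4.2) to each pair $(p,b)$ in our lists. The total probability is at most a polynomial times
$$\exp\big((h-q(H_1)-q(H_2)+4\epsilon_0+C\epsilon)\ell\big).$$
The exponent is negative by Theorem 3.1 and (3.18). ∎

### 4.2. Proof of the Shadow lemma

Fix $\epsilon$ as above, and take $K$ large in terms of $\epsilon$ and $\mu$. By Egorov's theorem, there is a set $E$ of positive measure on which $\Phi$ is bounded and on which (F1), (4.1) and Lemma 4.2 hold uniformly. Choose $r_0$ so that, for $\omega\in E$, each point of $B(\xi,r_0)$ has the form $\Phi yx_+$ with $y\in B_0$.

Fix $x=k_xx_+$ with $k_x\in\mathrm{SO}(d)$. Suppose that $x\in O(g)$, as witnessed by $(\omega,m)$. After discarding finitely many $g$, we may assume that $m$ is large. Write $x=g\Phi yx_+$ with $y\in B_0$.

By (2.1), $g\Phi=\Phi_{-m}a$, where $a=a_{-m}^{-1}$. The matrix $k_x^{-1}\Phi_{-m}aya^{-1}$ lies in $P$ and has norm $e^{o(m)}$. Up to a diagonal matrix of signs, we therefore have $g\Phi y=k_xe^t\mathsf n$. Here $t=m\lambda+o(m)$, and the entry of $\mathsf n\in N$ corresponding to $\alpha$ is at most $e^{-m|\alpha|+o(m)}$. Conjugating $\mathsf n$ and $y$ by $e^s$ gives
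$$D(g\Phi e^s,k_xe^{t+s})\le C\qquad\text{whenever }-\tfrac m2|\alpha|\le\alpha(s)\le0\text{ for all }\alpha.\tag{4.3}$$

Let $g'$ be a second such element, with data $\omega',m',t'$, and suppose that $|\langle t-t',\lambda\rangle|\le1$. We claim that $L=\|t-t'\|$ is bounded by a constant. Note that $m'=m+o(m)$ and $L=o(m)$.

Suppose that $L$ is large. Choose $c\in\mathbb R$ so that the least value of a simple root on $s=t-t'+c\lambda$ is zero. Then $|c|\le CL$, and the greatest value is comparable to $L$. By the pigeonhole principle, there is an integer $\ell$ such that no simple root takes a value in $(\epsilon\ell,2\Lambda\ell)$ on $s$ and the greatest value is at least $2\Lambda\ell$. We can take $\ell$ comparable to $L$, with constants depending only on $\epsilon$ and $\mu$. Thus $s$ is $\ell$-split.

Put $j'=-\lceil C_1L\rceil$ with $C_1$ large, and put $j=\lfloor j'+c\rfloor$. Define
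$$p=(gw_j(\omega))^{-1}g'w_{j'}(\omega'),\qquad b=w_\ell(\theta^{j'}\omega')\in\mathcal T_\ell.$$
We have $t'+j'\lambda=t+(j'+c)\lambda-s$. Applying (4.3) to $g$ and $g'$, and then (F1), gives
$$D(p,\Phi_je^{-s})=o(L),\qquad D(pb,\Phi_je^{\ell\lambda-s})=o(L).$$
So $\theta^j\omega$ has a $(K,\ell)$-companion. This contradicts the choice of $E$ and proves the claim.

By (4.3) with $s=0$ and by discreteness, each value of $\lfloor\langle t,\lambda\rangle\rfloor$ comes from a bounded number of elements $g$. If $D(e,g)\le T$, there are $O(T)$ possible values. ∎

## 5. Harish-Chandra estimates

Let $m$ be any quasi-invariant probability measure on $X$. We normalize matrix coefficients by $\Xi_n=\operatorname{Gr}(w_n)^{1/2}$. For $f,f'\in L^2(m)$ and $A\subset X$, put
$$J_n(f,f';A)=\Xi_n^{-1}\int_A|\pi_m(w_n)f|\,|f'|\,dm.$$

**Theorem 5.1.** *For all $\epsilon,\delta>0$, there are an event $\Omega_0$ of probability at least $1-\epsilon$ and a constant $C$ such that*
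$$\frac1L\sum_{n=1}^L\mathbb E\big[\mathbf 1_{\Omega_0}J_n(f,f';X\setminus B(\xi,\delta))\big]\le C\|f\|\,\|f'\|$$
*for all $f,f'$ and $L$. If $\delta'>0$ and the integral is further restricted to the points $x$ with $w_n^{-1}x\notin B(\eta_n,\delta')$, then the left side tends to zero as $L\to\infty$.*

### 5.1. Intermediate chambers

**Lemma 5.2.** *There are $c,T_0>0$ with the following property. For each $y\in X$, there are disjoint, possibly empty intervals $I_\sigma(y)\subset\mathbb R$ whose union has complement of length at most $T_0$, and*
$$\operatorname{dist}(e^{-t\lambda}y,x_\sigma)\le\exp\big(-c\operatorname{dist}(t,\mathbb R\setminus I_\sigma(y))\big),\qquad t\in I_\sigma(y).$$
*When non-empty, $I_+(y)$ is unbounded below and $I_-(y)$ is unbounded above.*

*Proof.* The flow $e^{-t\lambda}$ is a gradient flow on $X$ whose fixed points are the $x_\sigma$ [DKV]. In the standard affine chart centered at $x_\sigma$, it is diagonal and linear, with non-zero exponents. Choose small disjoint cubes in these charts, and let $I_\sigma(y)$ be the set of times spent in the cube around $x_\sigma$. Linearity gives the assertions about each interval. A gradient trajectory spends a uniformly bounded time outside a neighborhood of the fixed points. ∎

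Put
$$q_\sigma=\mathbf I(g_1;\Phi x_\sigma\mid\mathcal F_0),\qquad\check q_\sigma=\mathbf I\big(g_0;\Phi x_\sigma\mid(g_k)_{k\ge1}\big).$$

**Lemma 5.3.** *If $x_\sigma\ne x_\pm$, then $q_\sigma+\check q_\sigma\ge h+\epsilon_*$.*

*Proof.* The stabilizer of $x_\sigma$ in $U$ is $U_R$ for some $R\neq\emptyset,\Sigma$. Its stabilizer in $N$ is the transpose of $U_{\Sigma\setminus R}$. Reversing time exchanges the roles of $U$ and $N$. So Theorem 3.1, applied to $\mu$ and $\check\mu$, gives
$$q_\sigma=\min\{h,|\Sigma\setminus R|\},\qquad\check q_\sigma=\min\{h,|R|\}.$$
Now apply (3.18). ∎

### 5.2. Proof of Theorem 5.1

Choose $\epsilon_0>0$ small and an integer $M$ large, in terms of $h$, $\epsilon_*$ and $d$. Lemma 3.2 gives test functions $\varphi_\sigma$ and $\check\varphi_\sigma$ for the flags $\Phi x_\sigma$, in forward and reversed time, with error $\epsilon_0$.

Let $\check E$, $r_0$ and $\check O(g)$ be given by Lemma 4.1 for the reversed walk. Thus, for $k<n$,
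$$\theta^k\omega\in\check E\ \text{ and }\ w_k^{-1}x\in B(\eta_k,r_0)\quad\Longrightarrow\quad w_n^{-1}x\in\check O(w_n^{-1}w_k).\tag{5.1}$$

Choose $\Omega_0$ so that $\Phi$ is bounded on it and the following converge uniformly on it:

- the limits in (F1);
- the sequence $-\frac1k\log\mu^{*k}(w_k)$;
- the ergodic averages of $\psi_\sigma$, $\check\psi_\sigma$ and $\mathbf 1_{\check E}$.

Then fix $j_0$ large. The terms with $n\le j_0$ are bounded trivially, so let $n>j_0$ and $\omega\in\Omega_0$.

**Decomposition.** For $x\notin B(\xi,\delta)$, write $I_\sigma=I_\sigma(\Phi^{-1}x)$. The interval $I_+$ is bounded above by a constant. Put
$$j(x)=\min\big\{n,\max\{j_0,\lceil\inf I_-\rceil\}\big\},$$
with $\inf\emptyset=\infty$.

If $j=j(x)>j_0$, cut $[0,j)$ into $M$ equal blocks. Label a block by $\sigma$ if it lies in $I_\sigma$ at distance at least $j/M$ from the complement of $I_\sigma$. The number of unlabelled blocks is bounded in terms of $d$, and the labels $+$ and $-$ do not occur. If $j=j_0$, label no block.

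Let $A_{j,\iota}$ be the set of points $x$ with $j(x)=j$ and labelling $\iota$. The number of labellings is bounded independently of $j$.

We have $w_k^{-1}x=\Phi_ka_k^{-1}\Phi^{-1}x$. For $k\le2j$, the map $\Phi_ka_k^{-1}e^{k\lambda}$ is $e^{o(j)}$-Lipschitz on $X$. So, if $k$ lies in a block labelled $\sigma(k)$, Lemma 5.2 shows that $w_k^{-1}x$ is exponentially close to $\Phi_kx_{\sigma(k)}$. Define
$$M_{j,\iota}(x)=\prod_k\varphi_{\sigma(k)}(\theta^k\omega,w_k^{-1}x,g_{k+1}),\qquad\check M_{j,\iota}(x)=\prod_k\check\varphi_{\sigma(k)}(\theta^k\omega,w_k^{-1}x,g_k),$$
where $k$ runs over the labelled blocks. On $A_{j,\iota}$ we then have
$$\log M_{j,\iota}\ge Q:=\sum_k(q_{\sigma(k)}-2\epsilon_0),\qquad\log\check M_{j,\iota}\ge\check Q:=\sum_k(\check q_{\sigma(k)}-2\epsilon_0).\tag{5.2}$$

Let $j'$ be the minimum of $n$ and the first time $k\ge(1+\epsilon_0)j$ with $\theta^k\omega\in\check E$. Then $j\le j'\le(1+2\epsilon_0)j$. Put $b=w_n^{-1}w_{j'}$.

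If $j'<n$, then $\inf I_-\le j$, so $w_{j'}^{-1}x\in B(\eta_{j'},r_0)$ by Lemma 5.2. If $j'=n$, then $b=e$. In both cases, using (5.1) in the first,
$$w_n^{-1}A_{j,\iota}\subset\check O(b).\tag{5.3}$$
Moreover,
$$\Xi_n^2\ge\mu^{*j'}(w_{j'})\operatorname{Gr}(b^{-1})\ge e^{-(h+\epsilon_0)j'}\operatorname{Gr}(b^{-1}).\tag{5.4}$$

**Summation.** For fixed $j$, $\iota$ and $j\le j'\le n$, define on all of $\Omega$
$$Y=\int M_{j,\iota}\,|f'|^2\,dm,\qquad\check Y_n=\frac1{\operatorname{Gr}(b^{-1})}\int_{\check O(b)}\check M_{j,\iota}(w_ny)\,|f(y)|^2\,dm(y).$$
By Cauchy–Schwarz, $\Xi_nJ_n(f,f';A)\le\|f'\mathbf 1_A\|\,\|f\mathbf 1_{w_n^{-1}A}\|$. By Lemma 5.3 and the choice of $\epsilon_0$ and $M$,
$$Q+\check Q-(h+\epsilon_0)j'\ge\epsilon_*j/2\qquad(j>j_0).$$
So (5.2)–(5.4) give, on $\Omega_0$ and for all $j\ge j_0$,
$$J_n(f,f';A_{j,\iota})\le Ce^{-\epsilon_*j/4}\sum_{j\le j'\le\min(2j,n)}(Y\check Y_n)^{1/2}.\tag{5.5}$$

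Clearly $\mathbb EY=\|f'\|^2$. Next, the point $w_k^{-1}w_ny$ depends only on the increments after time $k$. Integrating the increments in increasing order shows that $\check M_{j,\iota}(w_ny)$ has conditional mean one given $(g_k)_{k>j}$. These increments determine $b$, and $\sum_n\mathbb P(b=g)\le\operatorname{Gr}(g^{-1})$. Since $\mu$ has finite support, Lemma 4.1 yields
$$\sum_{j'\le n\le L}\mathbb E\check Y_n\le\sum_{g:\,D(e,g)\le CL}\int_{\check O(g)}|f|^2\,dm\le CL\|f\|^2.$$
By Cauchy–Schwarz, the expectation of the right side of (5.5), averaged over $n\le L$, is at most $Cje^{-\epsilon_*j/4}\|f\|\,\|f'\|$. Summing over $j$ and $\iota$ proves the first assertion.

For fixed $j$, Lemma 5.2 shows that $w_n^{-1}A_{j,\iota}\subset B(\eta_n,\delta')$ for all large $n$, uniformly on $\Omega_0$. So in the second assertion only an arbitrarily remote tail of the sum over $j$ contributes, and the limit is zero. ∎

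## 6. Irreducibility of the boundary representation

### 6.1. Positivity of intertwiners

In this subsection, $n$ is uniform in $\{1,\dots,L\}$ and independent of $\omega$. The symbol $\approx$ means that the difference tends to zero in probability, on the stated event, as $L\to\infty$.

**Lemma 6.1.** *Let $f,f'$ be real Borel functions that are square integrable for $m$. Then*
$$\Xi_n^{-1}\langle\pi_m(w_n)f,f'\rangle\approx f(\eta_n)\,\Xi_n^{-1}\langle\pi_m(w_n)\mathbf 1,f'\rangle\qquad\text{on }\{\xi\notin\operatorname{supp}f'\},$$
$$\Xi_n^{-1}\langle\pi_m(w_n)f,f'\rangle\approx f'(\xi)\,\Xi_n^{-1}\langle\pi_m(w_n)f,\mathbf 1\rangle\qquad\text{on }\{\eta_n\notin\operatorname{supp}f\}.$$

*Proof.* For the first formula, we may discard an event of small probability and assume that $\operatorname{dist}(\xi,\operatorname{supp}f')\ge\delta$ and $\omega\in\Omega_0$.

Suppose that $f$ is continuous. Split the integral according to whether $w_n^{-1}x\in B(\eta_n,\delta')$. On the first part, the error is at most the oscillation of $f$ at scale $\delta'$ times $J_n(\mathbf 1,f';X\setminus B(\xi,\delta))$. The latter is bounded in probability by Theorem 5.1. The second part tends to zero by the same theorem.

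In general, approximate $f$ by continuous functions, both in $L^2(m)$ and in $\check\nu$-measure. The errors are controlled by Theorem 5.1 and by the fact that $\eta_n$ has law $\check\nu$.

The second formula is the first one applied to the reversal of $\theta^n\omega$. That walk has position $w_n^{-1}$ at time $n$ and the same normalization $\Xi_n$, and the roles of $\xi$ and $\eta_n$ are exchanged. ∎

**Proposition 6.2.** *Let $T:L^2(\nu)\to L^2(m)$ be a real intertwiner. Then one of the following holds.*

1. *$T$ commutes with multiplication by bounded Borel functions.*
2. *We have $\check\nu\ll m$. Moreover, after possibly replacing $T$ by $-T$, every non-zero $f\ge0$ satisfies $Tf>0$ $\check\nu$-almost everywhere outside $\operatorname{supp}f$.*

*Proof.* Suppose that $T^*f'$ vanishes outside $\operatorname{supp}f'$ for every $f'\ge0$. Then $T^*\mathbf 1_A=\mathbf 1_AT^*\mathbf 1_A$ for closed $A$, and hence for Borel $A$ by inner regularity. Applying this also to the complement of $A$ gives (1).

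Otherwise, after a change of sign, there are $f'\ge0$, $c>0$ and a set $A$ with $\nu(A)>0$, disjoint from $\operatorname{supp}f'$, on which $T^*f'\ge c$. Let $f\ge0$ be non-zero. We have
$$\langle\pi_\nu(w_n)f,T^*f'\rangle=\langle\pi_m(w_n)Tf,f'\rangle.$$
So, on the event $\{\xi\in A,\ \eta_n\notin\operatorname{supp}f\}$, Lemma 6.1 gives
$$T^*f'(\xi)\,\frac{\langle\pi_\nu(w_n)f,\mathbf 1\rangle}{\Xi_n}\approx Tf(\eta_n)\,\frac{\langle\pi_m(w_n)\mathbf 1,f'\rangle}{\Xi_n}.\tag{6.1}$$

Stopping the walk when it first reaches $g$ shows that $\nu\ge\frac{\operatorname{Gr}(g)}{\operatorname{Gr}(e)}\,g\nu$. Therefore
$$\langle\pi_\nu(g)f,\mathbf 1\rangle=\int f(g^{-1}x)\Big(\frac{d\nu}{d\,g\nu}(x)\Big)^{1/2}d\,g\nu(x)\ge\Big(\frac{\operatorname{Gr}(g)}{\operatorname{Gr}(e)}\Big)^{1/2}\int f\,d\nu.$$
Thus the left side of (6.1) is bounded below by a positive constant.

Put $A'=\{Tf\le0\}\setminus\operatorname{supp}f$. The right side of (6.1) is non-positive when $\eta_n\in A'$. Since the shift is mixing, $\mathbb P(\xi\in A,\ \eta_n\in A')\to\nu(A)\check\nu(A')$. Hence $\check\nu(A')=0$.

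This holds for every Borel representative of $Tf\in L^2(m)$. So $\check\nu\ll m$ outside $\operatorname{supp}f$. Taking two functions $f$ with disjoint supports gives $\check\nu\ll m$. ∎

### 6.2. Main theorem

*Proof of Theorem 2.1.* Suppose that there is a non-zero intertwiner from $\pi_\nu$ to $\pi_m$. We may take it to be real. In case (1) of Proposition 6.2, the measures $\nu$ and $m$ are not mutually singular, so $\nu\ll m$ by ergodicity. In case (2), $\check\nu\ll m$. This proves the second assertion.

Now take $m=\nu$, and suppose that $\pi_\nu$ is reducible. Then its commutant contains a real non-scalar operator $T$. By ergodicity, case (1) of Proposition 6.2 holds only for scalars. So $\check\nu\ll\nu$, and the two measures are equivalent by ergodicity.

Call a real intertwiner *positive off the diagonal* if it sends every non-zero $f\ge0$ to a function that is strictly positive almost everywhere outside $\operatorname{supp}f$. By Proposition 6.2, every non-scalar real intertwiner has this property up to sign. Testing on two functions with disjoint supports shows that the sign is the same for $T$ and $T^*$. Hence $T+T^*$ is not scalar.

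Let $Q\ne0,1$ be a spectral projection of $T+T^*$. It is a real intertwiner. Replacing $Q$ by $1-Q$ if necessary, we may assume that it is positive off the diagonal. Approximating from within by compact sets gives
$$\langle Qf_1,f_2\rangle>0\qquad\text{for all non-zero }f_1,f_2\ge0\text{ with }f_1f_2=0.$$

Let $f=f_+-f_-$ be a real function in the range of $Q$. If $f_+$ and $f_-$ were both non-zero, we would have
$$\langle Q|f|,|f|\rangle=\langle Qf,f\rangle+4\langle Qf_+,f_-\rangle>\|f\|^2,$$
which is impossible. So every real function in the range of $Q$ has constant sign. The range is therefore spanned by a single unit vector $f\ge0$.

Since $\pi_\nu$ preserves positivity, it fixes $f$. Then $f^2\nu$ is a $\Gamma$-invariant probability measure on $X$. It is stationary, so it equals $\nu$. This contradicts $w_n\nu\to\delta_\xi$, because $\nu$ has no atoms. Hence $\pi_\nu$ is irreducible. ∎
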